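# On the Sample Complexity of Decentralized Nonconvex Optimization with Data Reuse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of finding an $\epsilon$-stationary point of an $L$-smooth nonconvex population objective on $\mathbb R^d$ from $N=mn$ independent samples stored on $m$ agents. Let $\sigma$ bound the gradient noise and $\Delta$ the initial gap. Solving the associated finite-sum problem can require order $d\sigma^2/\epsilon^2$ samples, and one-pass stochastic gradient descent uses order $L\Delta\sigma^2/\epsilon^4$. We propose Cascaded Gradient Descent (CGD), a polynomial-time method that needs only
$$\tilde{\mathcal O}\left(\frac{\sigma^2}{\epsilon^2}+\frac{d\sigma}{\epsilon}\right)$$
samples. The bound depends on $L$ and $\Delta$ only logarithmically and does not require the individual losses to be smooth. For $d\le\sigma/\epsilon$ it is optimal up to logarithms, so in this range nonconvexity has no polynomial statistical cost. The proof rests on a new result on data reuse: $N$ samples can answer polynomially many adaptive statistical queries from an analyst with $M$ bits of memory, with average squared error $\tilde{\mathcal O}(1/N+M^2/N^2)$. We show that this error is near-optimal. We also obtain sample bounds that are logarithmic in the condition number under the Polyak–Łojasiewicz condition, and logarithmic in the radius for Goldstein stationarity.

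## 1 Introduction

We study the stochastic optimization problem
$$\min_{x\in\mathbb R^d}F(x)\triangleq\mathbb E_{z\sim P}[f(x;z)],\tag{1}$$
where $F$ is smooth but possibly nonconvex and $P$ is unknown. Each of $m$ agents in a connected network holds $n$ independent samples from $P$. The usual approach replaces (1) by the finite-sum problem
$$\min_{x\in\mathbb R^d}\hat F(x)\triangleq\frac1{mn}\sum_{i=1}^m\sum_{r=1}^nf(x;z_{i,r}).\tag{2}$$

The cost of solving (2) is well understood. Luo et al. [1] gave near-optimal bounds on communication, computation and oracle calls, and Peng et al. [2] closed the remaining oracle gap under individual smoothness. Luo et al. list the online problem (1) and the Kurdyka–Łojasiewicz (KL) condition as future directions. We consider both, and ask how small the population gradient can be made with the $N=mn$ samples that the network has.

There are two standard answers. The first uses each sample once. Stochastic gradient descent (SGD) then needs $\mathcal O(L\Delta\sigma^2\epsilon^{-4})$ samples [3], and recursive gradient estimators need $\mathcal O(\sigma^2\epsilon^{-2}+\bar L\Delta\sigma\epsilon^{-3})$ under $\bar L$-mean-squared smoothness [4, 5]. These rates are optimal as counts of gradient calls [6], but many calls can share one sample. The second answer solves (2) and appeals to uniform convergence of gradients [7, 8], which costs $\tilde{\mathcal O}(d\sigma^2\epsilon^{-2})$ samples.

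Both answers multiply $\sigma^2/\epsilon^2$, the cost of estimating one gradient, by a large factor. Methods from adaptive data analysis [9, 10] do the same, with the square root of the number of queries as the factor. For convex losses no such factor is needed. Foster et al. [11] distinguished sample complexity from oracle complexity and showed that the former is $\tilde\Theta(\sigma^2/\epsilon^2)$. Carmon et al. [12] showed that $\tilde{\mathcal O}(\epsilon^{-2}+d\epsilon^{-1})$ samples suffice for every empirical minimizer to have excess risk $\epsilon$. These arguments use convexity. Arora et al. [13] note that the nonconvex sample complexity is unresolved.

In this paper we prove an additive bound without convexity. CGD finds a point with
$$\mathbb E\|\nabla F(x)\|\le\tilde{\mathcal O}\left(\frac{\sigma}{\sqrt N}+\frac{\sigma d}{N}\right).$$
It is gradient descent on a finite sum whose weights are continually corrected by less frequently used parts of the data. Some departure from (2) is necessary, since we give an instance on which every stationary point of (2) has population gradient of order at least $\sigma\sqrt{d/N}$. To our knowledge, this is the first nonconvex sample bound that is polylogarithmic in $L\Delta$ and has no factor of $d$ in its $\sigma^2/\epsilon^2$ term.

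## 2 Preliminaries

### 2.1 Notations

We write $\|\cdot\|$ for the Euclidean norm and $F^*=\inf F$. For a function $q$ on the sample space $\mathcal Z$, let $Pq=\mathbb E_{z\sim P}[q(z)]$. The map $\operatorname{clip}$ is the projection onto $[-1,1]$. The letters $C,C_1,C_2$ denote absolute constants, and $C$ may change from line to line. The notation $\tilde{\mathcal O}$ hides polylogarithmic factors in the problem parameters. All functions are measurable.

### 2.2 Problem Settings

**Assumption 1 (initial gap).** $F(0)-F^*\le\Delta$.

**Assumption 2 (global smoothness).** $\|\nabla F(x)-\nabla F(y)\|\le L\|x-y\|$ for all $x,y$.

**Assumption 3 (bounded noise).** Each sample $z$ provides a map $g(\cdot\,;z)$ such that $\mathbb E_z[g(x;z)]=\nabla F(x)$ and $\|g(x;z)-\nabla F(x)\|\le\sigma$ for all $x$ and $z$.

The main example is $g=\nabla f$. For differentiable $G$-Lipschitz losses, Assumption 3 holds with $\sigma=2G$. The assumption is stronger than bounded variance, but it does not require $g(\cdot\,;z)$ to be continuous. As in [1], one evaluation of $g$ is a local incremental first-order oracle (LIFO) call, and the agents share a random seed.

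**Assumption 4 (network).** There is a symmetric matrix $W\in\mathbb R^{m\times m}$ with $W\mathbf 1=\mathbf 1$, $0\preceq W\preceq I$ and spectral gap $\gamma=1-\lambda_2(W)>0$, whose off-diagonal entries vanish outside the edges of the network.

We model an optimization method as an analyst that asks statistical queries and has limited memory.

**Definition 1.** An *analyst with $Q$ queries and $M$ bits* first draws a seed that is independent of the samples. Given the seed, it is a deterministic machine with one initial state and at most $2^M$ possible states in each round. In round $t$, its state determines a query $q_t:\mathcal Z\to[-1,1]$. It receives an answer $a_t$, and its next state is a function of $t$, its current state and $a_t$. The machine may depend on $P$. The error of the answering mechanism is
$$\operatorname{err}\triangleq\frac1Q\sum_{t=1}^Q\mathbb E(a_t-Pq_t)^2.$$

## 3 The Algorithm and Main Results

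The mechanism Cascade (Algorithm 1) divides the data into levels. Each level estimates $Pq$ by a weighted mean of its own samples. Level $0$ answers every query and is therefore soon overfitted. On a random half of the queries, its weights take a least-mean-squares step towards the estimate of level $1$. Level $1$ is used half as often and is corrected in the same way by level $2$. The last level is almost never used, so it stays accurate.

**Algorithm 1: Cascade.** The input is $N$ samples, the number of queries $Q$, and an integer $b\ge1$.

1. Set $J=\lceil\log_2(QN)\rceil$ and $s=\lfloor N/(J+1)\rfloor$. Form disjoint levels $0,\dots,J$ of $s$ samples each, and let $\hat P_j$ be the average over level $j$. Let $\operatorname{rd}(y)$ be a point of $\mathcal G=\{-1,-1+1/s,\dots,1\}$ nearest to $y$.
2. For $t=1,\dots,Q$:
   - (a) For every $j$ such that $b2^j$ divides $t-1$, reset $h_j\leftarrow0$.
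   - (b) Receive $q_t$ and set $a_{t,j}=\operatorname{rd}\big(\hat P_j[(1+h_j/2)q_t]\big)$ for $j=0,\dots,J$.
   - (c) Draw $\zeta_t\in\{0,\dots,J\}$ independently, with $\mathbb P(\zeta_t\ge j)=2^{-j}$.
   - (d) For every $j<\zeta_t$, update $h_j\leftarrow h_j+(a_{t,j+1}-a_{t,j})q_t$.
   - (e) Answer $a_t=a_{t,0}$.

The function $h_j$ is needed only on the samples of level $j$, so the mechanism stores one number per sample. The values $a_{t,j}$ with $j>\zeta_t$ have no effect on the run.

CGD (Algorithm 2) obtains each gradient from $d$ queries to Cascade. Let $H$ be an orthogonal $d\times d$ matrix with entries at most $\sqrt{2/d}$ in absolute value, such as the discrete cosine transform.

**Algorithm 2: CGD.** The input is $N$ samples and parameters $\varepsilon,\ell,T$.

1. Set aside one sample $z_0$. Start Cascade on the others with $Q=dT$ and $b=d$. Set $x^0=0$, $R=4\sigma\sqrt{\ell/d}$ and $\tau=\varepsilon/(2L\sqrt d)$.
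2. For $k=0,\dots,T-1$:
   - (a) Set $U_k=HD_k$, where $D_k$ is diagonal with independent uniform signs.
   - (b) For $i=1,\dots,d$, ask the query
   $$q_{k,i}(z)=\operatorname{clip}\big([U_k(g(x^k;z)-g(x^k;z_0))]_i/R\big).$$
   Collect the answers in $a^k\in\mathbb R^d$.
   - (c) Set $v^k=g(x^k;z_0)+RU_k^\top a^k$. Let $x^{k+1}$ be a point of $\tau\mathbb Z^d$ nearest to $x^k-v^k/L$.
3. Output $x^{\rm out}$ chosen uniformly from $x^0,\dots,x^{T-1}$. Under the Polyak–Łojasiewicz condition, output $x^T$.

The components have precedents. Using a holdout to correct overfitting, and bounding overfitting by description length, come from Dwork et al. [9]. Correcting a reweighted data set on the queries it gets wrong is the idea of private multiplicative weights [14]. Lemma 3 below is a form of the unit energy gain of the least-mean-squares filter [15]. The resets are motivated by the recycling of randomness in space-bounded computation [16]. Feldman et al. [17] use random rotations to reduce vector means to scalar queries. Zrnic and Hardt [18] study analysts with other restrictions on their dependence on the past. The new ingredient is the cascade with nested resets, which makes the error depend only logarithmically on the number of queries.

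**Theorem 1.** Suppose Assumptions 1–3 hold and $0<\epsilon\le\sigma$. Run CGD with $\varepsilon=\epsilon$, $T=\lceil4L\Delta/\epsilon^2\rceil$ and $\ell=\ln(6dNT)$. If
$$N\ge C_1\left(\frac{\ell^4\sigma^2}{\epsilon^2}+\frac{\ell^3d\sigma}{\epsilon}\right),$$
then $\mathbb E\|\nabla F(x^{\rm out})\|^2\le\epsilon^2$.

Theorem 1 follows from a guarantee for Cascade that holds for every analyst.

**Theorem 2.** Let $\ell\ge\ln(3QN)$ and $N\ge J+1$. For every $P$ and every analyst with $Q$ queries and $M\le b\ell$ bits, Cascade satisfies
$$\operatorname{err}\le C\left(\frac{\ell^3}{N}+\frac{\ell^5b^2}{N^2}\right).$$
In particular, $b=\lceil M/\ell\rceil$ gives $\operatorname{err}=\tilde{\mathcal O}(1/N+M^2/N^2)$.

**Corollary 1.** Under Assumption 4 and the settings of Theorem 1, CGD can be run on the network with $\mathcal O(T\ln(2m)/\sqrt\gamma)$ communication rounds and at most $NT$ LIFO calls. Every agent obtains $x^{\rm out}$.

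**Table 1.** Samples sufficient for an $\epsilon$-stationary point of $F$, up to logarithms, when $\epsilon\le\min\{\sigma,\sqrt{L\Delta}\}$. The first two rows need only bounded variance in place of Assumption 3. The fourth row applies [10] to the $dT$ queries of Algorithm 2.

| Method | Samples | Individual smoothness required |
|---|---|---|
| One-pass SGD [3] | $L\Delta\sigma^2/\epsilon^4$ | none |
| SPIDER, PAGE [4, 5] | $\sigma^2/\epsilon^2+\bar L\Delta\sigma/\epsilon^3$ | mean-squared |
| Solving (2) on a bounded region [7, 8] | $d\sigma^2/\epsilon^2$ | smooth losses |
| Differentially private answers [10] | $\sqrt{dL\Delta}\,\sigma^2/\epsilon^3$ | none |
| **CGD (Theorem 1)** | $\sigma^2/\epsilon^2+d\sigma/\epsilon$ | none |
| Lower bound (Proposition 1) | $\sigma^2/\epsilon^2$ | |

**Remark 1.** Take $L=\bar L=\Delta=\sigma=1$. CGD needs fewer samples than SGD when $d\ll\epsilon^{-3}$, and fewer than SPIDER when $d\ll\epsilon^{-2}$. For $d=1/\epsilon$ it needs $\tilde{\mathcal O}(\epsilon^{-2})$ samples, while every earlier bound in Table 1 is at least $\epsilon^{-3}$.

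**Remark 2.** There is no conflict with the oracle lower bounds of [6], because CGD evaluates each sample many times. For $d\le\sigma/\epsilon$ it makes as many gradient calls as SGD, up to logarithms, on a data set smaller by a factor of about $L\Delta/\epsilon^2$. The round bound in Corollary 1 has the same order as that of [1], although our messages contain $\tilde{\mathcal O}(d^2)$ numbers.

## 4 The Complexity Analysis for CGD

For Algorithm 1, define
$$\delta_{t,j}\triangleq Pq_t-a_{t,j},\qquad E_j\triangleq\frac1Q\sum_{t=1}^Q\mathbb E\,\delta_{t,j}^2.$$
Thus $|\delta_{t,j}|\le2$ and $\operatorname{err}=E_0$. We will show that $E_j$ exceeds $E_{j+1}$ by a small additive term. The coefficient of $E_{j+1}$ must be one, because a larger constant would compound over the $J$ levels.

### 4.1 Some Basic Lemmas

The first lemma is an offset concentration inequality in the sense of [19].

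**Lemma 1.** Let $\hat P$ be the average over $s$ independent samples from $P$. Fix $h:\mathcal Z\to[-A,A]$ and $B>0$. With probability at least $1-e^{-B}$,
$$(P-\hat P)h\le\frac14\hat Ph^2+\frac{(4+2A)B}{s}.\tag{3}$$

*Proof.* Let $\lambda=1/(4+2A)$, so that $|\lambda h|\le1/2$. Since $e^{y-y^2}\le1+y$ for $|y|\le1/2$,
$$P\exp(-\lambda h-\lambda^2h^2)\le1-\lambda Ph\le e^{-\lambda Ph}.$$
By independence, $\mathbb E\exp\big(s\lambda((P-\hat P)h-\lambda\hat Ph^2)\big)\le1$. Markov's inequality and $\lambda\le1/4$ give (3). ∎

**Lemma 2.** Under Assumption 2, if $x^+=x-(\nabla F(x)+e)/L$, then
$$F(x^+)\le F(x)-\frac{\|\nabla F(x)\|^2}{2L}+\frac{\|e\|^2}{2L}.$$

*Proof.* Substitute $x^+$ into $F(x^+)\le F(x)+\langle\nabla F(x),x^+-x\rangle+\frac L2\|x^+-x\|^2$. ∎

### 4.2 The Recursion over the Levels

Fix $j<J$. The resets of $h_j$ divide the rounds into intervals of length at most $b2^j$, which we call *epochs* of level $j$. For an epoch $I$, let
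$$\mathcal U=\{t\in I:\zeta_t>j\},\qquad r_t=a_{t,j+1}-a_{t,j},$$
$$h=\sum_{t\in\mathcal U}r_tq_t,\qquad A=\sum_{t\in\mathcal U}|r_t|,\qquad X_I=\sum_{t\in\mathcal U}\big(\delta_{t,j}^2-\delta_{t,j+1}^2\big).$$
Here $h$ is the value of $h_j$ at the end of the epoch, and $|h|\le A$.

**Lemma 3.** If (3) holds for this $h$ and $A$ with $\hat P=\hat P_j$, then
$$X_I\le\frac{8B+2|\mathcal U|}{s}+\frac{8|\mathcal U|B^2}{s^2}.$$

*Proof.* All sums are over $t\in\mathcal U$. Let $h^t$ be the value of $h_j$ before the update in round $t$, and let $\mu_t=\hat P_j[(1+h^t/2)q_t]$. Telescoping gives
$$\hat P_jh^2=\sum\big(2r_t\hat P_j[h^tq_t]+r_t^2\hat P_jq_t^2\big).$$
Since $|q_t|\le1$, it follows that
$$\sum r_t(Pq_t-\mu_t)\le(P-\hat P_j)h-\frac14\hat P_jh^2+\frac14\sum r_t^2.\tag{4}$$

We next check that $r_t(a_{t,j}-\mu_t)\ge-1/s$. If $|\mu_t|\le1$, this follows from $|r_t|\le2$ and $|a_{t,j}-\mu_t|\le1/(2s)$. If $\mu_t>1$, then $a_{t,j}=1$ and both factors are nonpositive. The case $\mu_t<-1$ is symmetric. Therefore
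$$r_t\delta_{t,j}\le r_t(Pq_t-\mu_t)+1/s.$$

Because $r_t=\delta_{t,j}-\delta_{t,j+1}$, we have $2r_t\delta_{t,j}=r_t^2+\delta_{t,j}^2-\delta_{t,j+1}^2$. Combining these facts with (4) and then (3) gives
$$X_I\le2(P-\hat P_j)h-\frac12\hat P_jh^2-\frac12\sum r_t^2+\frac{2|\mathcal U|}s\le\frac{8B+2|\mathcal U|}s+\sum\left(\frac{4B|r_t|}s-\frac{r_t^2}2\right).$$
Each term of the last sum is at most $8B^2/s^2$. ∎

The function $h$ depends on the samples of level $j$. The next lemma uses the memory bound to show that it belongs to a small family that does not.

**Lemma 4.** Assume the settings of Theorem 2. Let $\nu=|\{t\in I:\zeta_t\ge j\}|$. Let $M_I=0$ if $I$ is the first epoch, and $M_I=M$ otherwise. Then
$$\mathbb E[X_I\mid\zeta_1,\dots,\zeta_Q]\le\frac{8M_I+28\nu\ell}{s}+\frac{16\nu M^2+144\nu^3\ell^2}{s^2}.$$

*Proof.* Note that $|\mathcal U|\le\nu$. If $\nu=0$, then $X_I=0$, so assume $\nu\ge1$. Condition on all $\zeta_t$, on the analyst's seed, and on the samples of levels $0,\dots,j-1$. The samples of level $j$ are still independent draws from $P$.

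Define the *record* of the epoch to consist of

- the analyst's state in the first round of $I$;
- the values $a_{t,j}$ for $t\in I$ with $\zeta_t\ge j$;
- the values $a_{t,j+1}$ for $t\in\mathcal U$.

Since $|\mathcal G|=2s+1\le e^\ell$, there are at most $2^{M_I}e^{2\nu\ell}$ possible records.

The record determines $h$ and $A$. Indeed, all of $h_0,\dots,h_j$ are reset at the start of $I$, because $b2^i$ divides $b2^j$ for $i\le j$. We can then replay the epoch round by round:

- The analyst's state gives $q_t$.
- For $i<j$, the value $a_{t,i}$ is computed from $h_i$ and the conditioned samples.
- The update of $h_i$ for $i\le j$ occurs only if $\zeta_t>i$. It uses $a_{t,i}$ and $a_{t,i+1}$, each of which has been computed or is in the record.
- The answer $a_{t,0}$ has been computed if $j\ge1$, and is in the record if $j=0$. It gives the next state.

The same replay assigns a pair $(h,A)$ with $|h|\le A$ to every possible record, without using the samples of level $j$.

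Apply Lemma 1 to all these pairs with $B=M_I+(2\nu+1)\ell\le M_I+3\nu\ell$. By a union bound, (3) holds for all of them except with probability $e^{-\ell}\le1/(3s)$. When it holds, Lemma 3 applies. Otherwise $X_I\le4\nu$. The conditional expectation of $X_I$ is therefore at most
$$\frac{8B+2\nu}s+\frac{8\nu B^2}{s^2}+\frac{4\nu}{3s}.$$
The claim follows from $\ell\ge1$ and $B^2\le2M^2+18\nu^2\ell^2$. ∎

**Lemma 5.** Under the settings of Theorem 2, for every $j<J$,
$$E_j\le E_{j+1}+\frac{72\ell}{s}+\frac{1472\,b^2\ell^2}{s^2}.$$

*Proof.* Both $\delta_{t,j}$ and $\delta_{t,j+1}$ are determined before $\zeta_t$ is drawn. Hence
$$\sum_I\mathbb EX_I=2^{-j-1}Q(E_j-E_{j+1}).$$
In an epoch $I$, the count $\nu$ is binomial with mean $\rho_I=|I|2^{-j}\le b$. Thus
$$\mathbb E\nu^3\le\rho_I+3\rho_I^2+\rho_I^3\le5\rho_Ib^2.$$
Moreover, $\sum_I\rho_I=Q2^{-j}$, and there are at most $Q/(b2^j)$ epochs after the first. Lemma 4 gives
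$$\sum_I\mathbb EX_I\le Q2^{-j}\left(\frac{8M/b+28\ell}s+\frac{16M^2+720b^2\ell^2}{s^2}\right).$$
Now use $M\le b\ell$. ∎

### 4.3 The Proof of Theorem 2

The function $h_J$ is never updated, so $a_{t,J}=\operatorname{rd}(\hat P_Jq_t)$. The probability that $\zeta_{t'}=J$ for some $t'<t$ is at most $Q2^{-J}\le1/s$.

Conditionally on the complementary event, $q_t$ is independent of the samples of level $J$. The conditional expectation of $\delta_{t,J}^2$ is then at most $2/s+2/(2s)^2\le3/s$. Since $\delta_{t,J}^2\le4$ always, we obtain $E_J\le7/s$.

Summing Lemma 5 over $j$ gives
$$E_0\le\frac7s+J\left(\frac{72\ell}s+\frac{1472\,b^2\ell^2}{s^2}\right).$$
Finally, $J+1\le2\ell$ and $s\ge N/(2(J+1))\ge N/(4\ell)$. ∎

### 4.4 The Proof of Theorem 1

Define $e^k$ by $x^{k+1}=x^k-(\nabla F(x^k)+e^k)/L$. The following lemma is also used in Section 6.

**Lemma 6.** Suppose Assumptions 1–3 hold. Let $0<\varepsilon\le\sigma$, $T\ge1$ and $\ell\ge\ln\big(3dN(T+L\Delta/\varepsilon^2)\big)$. If $N\ge C_1(\ell^4\sigma^2/\varepsilon^2+\ell^3d\sigma/\varepsilon)$, then CGD satisfies
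$$\frac1T\sum_{k=0}^{T-1}\mathbb E\|e^k\|^2\le\frac{\varepsilon^2}2.$$

*Proof.* **Part I: memory.** Rounding to the lattice contributes at most $L\tau\sqrt d/2=\varepsilon/4$ to $\|e^k\|$. For every sequence of answers in $\mathcal G$, we therefore have
$$\|e^k\|\le\sigma+R\sqrt d+\varepsilon/4\le\bar e\triangleq6\sigma\sqrt\ell.$$
Lemma 2 gives $\sum_{k<T}\|\nabla F(x^k)\|^2\le2L\Delta+T\bar e^2$. By the Cauchy–Schwarz inequality, every iterate satisfies
$$\frac{\|x^k\|}\tau\le\frac{2\sqrt d}{\varepsilon}\left(\sqrt{2TL\Delta}+2T\bar e\right)\le e^{C\ell}.$$
The last step holds because each of $d$, $T$, $L\Delta/\varepsilon^2$, $\sigma/\varepsilon$ and $\ell$ is at most $e^\ell$. Thus $x^k$ has at most $e^{Cd\ell}$ possible values.

Regard Algorithm 2 as an analyst whose seed consists of $z_0$ and the matrices $D_k$. Its state is $x^k$ together with the answers already received in iteration $k$. It has at most $C_2d\ell$ bits, for some $C_2\ge1$. For large $C_1$, Theorem 2 applies with $N-1$ samples, $b=d$, and $C_2\ell$ in place of $\ell$. It gives
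$$\operatorname{err}\le C\left(\frac{\ell^3}N+\frac{\ell^5d^2}{N^2}\right).$$

**Part II: clipping.** Let $y^k(z)=g(x^k;z)-g(x^k;z_0)$, so that $\|y^k(z)\|\le2\sigma$. The signs in $D_k$ are independent of $(x^k,z_0)$. For fixed $z$, the coordinate $[U_ky^k(z)]_i$ is a sum of random signs whose squared coefficients add up to at most $8\sigma^2/d$. By Hoeffding's inequality, it exceeds $R$ in absolute value with probability at most $2e^{-\ell}$. Clipping changes it by at most $2\sigma$. Jensen's inequality now gives
$$\mathbb E\sum_{i=1}^d\big(R\,Pq_{k,i}-[U_kPy^k]_i\big)^2\le8d\sigma^2e^{-\ell}\le\frac{3\sigma^2}N.$$

**Part III: the gradient error.** Since $U_k$ is orthogonal, $\|v^k-\nabla F(x^k)\|=\|Ra^k-U_kPy^k\|$. Parts I and II imply
$$\frac1T\sum_k\mathbb E\|v^k-\nabla F(x^k)\|^2\le2dR^2\operatorname{err}+\frac{6\sigma^2}N\le C\sigma^2\left(\frac{\ell^4}N+\frac{\ell^6d^2}{N^2}\right).$$
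This is at most $\varepsilon^2/8$ for large $C_1$. The lemma follows from $\|e^k\|^2\le2\|v^k-\nabla F(x^k)\|^2+\varepsilon^2/8$. ∎

The parameters of Theorem 1 satisfy the conditions of Lemma 6. Summing Lemma 2 over $k$ yields
$$\mathbb E\|\nabla F(x^{\rm out})\|^2\le\frac{2L\Delta}T+\frac1T\sum_k\mathbb E\|e^k\|^2\le\epsilon^2,$$
which proves Theorem 1. ∎

### 4.5 The Proof of Corollary 1

A Chebyshev polynomial gives a polynomial $p$ of degree $\mathcal O(\ln(2m)/\sqrt\gamma)$ with $p(1)=1$ and $|p|\le1/(2m)$ on $[0,1-\gamma]$. Every entry of $p(W)$ is within $1/(2m)$ of $1/m$, and is therefore positive. Hence the diameter of the network is $\mathcal O(\ln(2m)/\sqrt\gamma)$. Fix a shortest-path tree rooted at the agent holding $z_0$.

In iteration $k$, the root broadcasts $g(x^k;z_0)$, and each agent evaluates $g(x^k;z)$ on its own samples. Since $b=d$, resets occur only at the start of an iteration. After performing them, the agents sum their contributions to
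$$\hat P_j[(1+h_j/2)q_{k,i}]\qquad\text{and}\qquad\hat P_j[q_{k,i}q_{k,i'}]$$
along the tree, for all $j,i,i'$. The root broadcasts the totals.

During the iteration, $h_j$ changes only by a linear combination of $q_{k,1},\dots,q_{k,d}$. The totals and the shared variables $\zeta_t$ therefore let every agent reproduce all $d$ rounds of Cascade. Each agent then updates its own weights and computes $x^{k+1}$. An iteration uses three traversals of the tree and at most $N$ LIFO calls. ∎

## 5 The Lower Bounds

We give three lower bounds. They apply, respectively, to all learners, to all methods that solve (2) to high accuracy, and to the query problem of Theorem 2.

### 5.1 The Lower Bound for All Learners

The following bound is standard [11, 13]. It shows that Theorem 1 is near-optimal for $d\le\sigma/\epsilon$.

**Proposition 1.** If $\epsilon\le\min\{\sigma/16,\sqrt{L\Delta/8}\}$, any learner that guarantees $\mathbb E\|\nabla F(x)\|\le\epsilon$ under Assumptions 1–3 needs $\Omega(\sigma^2/\epsilon^2)$ samples.

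*Proof.* Let $f(x;z)=\frac L2\|x\|^2-zx_1$, where $z\in\{\pm\sigma/2\}$ has mean $4\epsilon$ or $-4\epsilon$. Both instances satisfy the assumptions. By Markov's inequality, the sign of the output coordinate $x_1$ identifies the instance with probability at least $3/4$. The two distributions have Kullback–Leibler divergence $\mathcal O(\epsilon^2/\sigma^2)$, so Pinsker's inequality gives the claim. ∎

### 5.2 The Lower Bound for the Finite-Sum Problem

Empirical minimizers are known to overfit in high dimension [20, 21]. The next result shows that all stationary points of (2) can miss the rate of Theorem 1, even when $F$ is strongly convex.

**Theorem 3.** Let $2\le d\le N$. There is an instance with smooth losses and strongly convex $F$ that satisfies Assumptions 1–3 with $\sigma=2$, $\Delta=1$ and $L\le200(dN)^{3/2}$, and has the following property. There is a function $\Gamma$ of the samples with
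$$\mathbb E\Gamma\ge\frac14\sqrt{\frac{d-1}N}$$
such that every $x$ with $\|\nabla\hat F(x)\|\le1/(100dN)$ satisfies $\|\nabla F(x)\|\ge\Gamma$.

*Proof.* Let $p=d-1$, $\lambda=\sqrt{pN}$ and $\theta=1/(100\lambda^3)$. Let $z$ be uniform on $\{\pm p^{-1/2}\}^p$. For $x=(u,y)\in\mathbb R^p\times\mathbb R$, set
$$f(u,y;z)=\frac12\|u\|^2+\frac{y^2}\theta-\langle u,z\rangle-\theta\sin(y/\theta)\sin(\lambda\langle u,z\rangle).$$
By symmetry, $F(u,y)=\frac12\|u\|^2+y^2/\theta$. The squared gradient noise is at most $(1+\theta\lambda)^2+1\le4$.

Label the samples $z_1,\dots,z_N$ and let $\bar z$ be their mean. The function $\phi(u)=\frac1N\sum_i\sin(\lambda\langle u,z_i\rangle)$ is $\lambda$-Lipschitz. If $\|\nabla\hat F(u,y)\|\le1/(100dN)\le\theta\lambda$, then
$$\|u-\bar z\|\le2\theta\lambda,\qquad|2y/\theta-\cos(y/\theta)\phi(u)|\le\theta\lambda.$$
The second inequality implies $|y/\theta|\le0.505$, so $\cos(y/\theta)\ge0.87$. Consequently,
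$$\|\nabla F(u,y)\|\ge|2y/\theta|\ge\Gamma\triangleq0.87|\phi(\bar z)|-3\theta\lambda^2.$$

Write $\lambda\langle\bar z,z_1\rangle=\sqrt{p/N}+Y$. The variable $Y$ is symmetric and $\mathbb EY^2\le1$, so $\mathbb E\cos Y\ge1/2$. Hence
$$\mathbb E\phi(\bar z)=\sin\big(\sqrt{p/N}\big)\,\mathbb E\cos Y\ge0.42\sqrt{p/N}.$$
Since $3\theta\lambda^2\le0.03\sqrt{p/N}$, the claim follows. ∎

On this instance with $d$ of order $\sqrt N$, solving (2) leaves a population gradient of order at least $N^{-1/4}$, whereas CGD achieves $\tilde{\mathcal O}(N^{-1/2})$.

### 5.3 The Lower Bound for Answering Queries

Call a mechanism *natural* if it sees each query only through its values on the $N$ samples. Cascade is natural. We show that its $M^2/N^2$ term is necessary up to logarithms. The proof is the interactive fingerprinting attack of [22, 23], applied to a small subpopulation and with its memory counted.

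**Theorem 4.** For all integers $K\ge100$ and $N\ge1$, there are a distribution $P$ and an analyst with $Q=K^2$ queries and $\mathcal O(K\log K)$ bits against which every natural mechanism has
$$\operatorname{err}\ge\frac1{10}\min\left\{1,\frac K{100N}\right\}^2.$$

*Proof.* Let $\pi=\min\{1,K/(100N)\}$. The distribution $P$ puts mass $\pi/K$ on each of $1,\dots,K$ and the remaining mass on $0$. The set $\mathcal I\subseteq\{1,\dots,K\}$ of sampled nonzero elements satisfies $\mathbb E|\mathcal I|\le K/100$.

The seed contains independent variables $u_t$ uniform on $[-1,1]$, and signs $v_{t,i}$ that are conditionally independent with mean $u_t$. The analyst keeps a score for each $i$, initially zero. Let $\mathcal A_t$ be the set of elements whose score has reached $10K$ before round $t$. The query is $q_t(i)=v_{t,i}$ for $i\notin\mathcal A_t\cup\{0\}$, and is zero elsewhere.

On receiving $a_t$, the analyst sets $y_t=\operatorname{clip}(a_t/\pi)$. For each $i\notin\mathcal A_t$, it adds $y_t(v_{t,i}-u_t)$ to the score, rounded down to a multiple of $1/Q$. Each score has at most $4Q^2+1$ values, which gives the memory bound.

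Condition on the samples and the past. In round $t$, the mechanism sees only the signs indexed by $\mathcal I_t=\mathcal I\setminus\mathcal A_t$. Given these signs, the mean of $u_t$ is $\sum_{i\in\mathcal I_t}v_{t,i}/(|\mathcal I_t|+2)$. Therefore
$$\mathbb E\sum_{i\in\mathcal I_t}y_t(v_{t,i}-u_t)=2\,\mathbb E[y_tu_t]\ge\frac13-\mathbb E(y_t-u_t)^2.$$
For each $i$, the unrounded increments add up to at most $10K+3$. Summing over $t$ gives
$$\frac1Q\sum_t\mathbb E(y_t-u_t)^2\ge\frac13-\frac{K(10K+3)}{100K^2}\ge0.23.\tag{5}$$

For $i\notin\mathcal I$, the unrounded increments are martingale differences with variance at most one. By Kolmogorov's inequality, such an element ever enters $\mathcal A_t$ with probability at most $Q/(10K)^2=1/100$. Thus $\mathbb E|\mathcal A_t|\le K/50$. Since
$$\frac{Pq_t}\pi-u_t=\frac1K\sum_{i\notin\mathcal A_t}(v_{t,i}-u_t)-\frac{u_t|\mathcal A_t|}K,$$
we obtain $\mathbb E(Pq_t/\pi-u_t)^2\le1/K+1/150\le0.02$.

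Finally, $|a_t-Pq_t|\ge\pi|y_t-Pq_t/\pi|$, because $Pq_t/\pi\in[-1,1]$. The triangle inequality and (5) give
$$\operatorname{err}\ge\pi^2\big(\sqrt{0.23}-\sqrt{0.02}\big)^2\ge\pi^2/10.\qquad∎$$

## 6 The Results under the PL Condition

**Assumption 5 (Polyak–Łojasiewicz, PL).** For some $0<\mu\le L$ and all $x$, we have $F(x)-F^*\le\|\nabla F(x)\|^2/(2\mu)$.

Let $\kappa=L/\mu$. One-pass SGD needs $\tilde{\mathcal O}(\kappa\sigma^2/(\mu\epsilon))$ samples to reach excess risk $\epsilon$ [24]. With CGD, the condition number enters the sample bound only through logarithms.

**Theorem 5.** Suppose Assumptions 1–3 and 5 hold and $0<\epsilon\le\min\{\Delta,\sigma^2/(3\mu)\}$. Run CGD with $T=\lceil\kappa\ln(2\Delta/\epsilon)\rceil$, $\varepsilon^2=2L\epsilon/T$, and the smallest $\ell$ allowed by Lemma 6. Then
$$N=\tilde{\mathcal O}\left(\frac{\sigma^2}{\mu\epsilon}+\frac{d\sigma}{\sqrt{\mu\epsilon}}\right)$$
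samples suffice for $\mathbb E[F(x^T)-F^*]\le\epsilon$.

*Proof.* We have $2\mu\epsilon/(1+\ln(2\Delta/\epsilon))\le\varepsilon^2\le3\mu\epsilon\le\sigma^2$. Hence Lemma 6 applies with the stated sample size. Lemma 2 and Assumption 5 give
$$F(x^{k+1})-F^*\le(1-1/\kappa)(F(x^k)-F^*)+\frac{\|e^k\|^2}{2L}.$$
Therefore $\mathbb E[F(x^T)-F^*]\le e^{-T/\kappa}\Delta+T\varepsilon^2/(4L)\le\epsilon$. ∎

The instance of Proposition 1, with $L$ replaced by $\mu$ and $\epsilon$ by $\sqrt{2\mu\epsilon}$, shows that $\Omega(\sigma^2/(\mu\epsilon))$ samples are necessary for small $\epsilon$. Theorem 5 is thus near-optimal for $d\le\sigma/\sqrt{\mu\epsilon}$. A similar bound holds under any global KL-type inequality.

**Corollary 2.** Suppose Assumptions 1–3 hold and $\|\nabla F(x)\|\ge\varphi(F(x)-F^*)$ for all $x$, where $\varphi$ is nondecreasing and $0<\varphi(\epsilon)\le3\sigma$. Then $\tilde{\mathcal O}(\sigma^2/\varphi(\epsilon)^2+d\sigma/\varphi(\epsilon))$ samples suffice to obtain $F(x^{\rm out})-F^*\le\epsilon$ with probability at least $8/9$.

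*Proof.* Apply Theorem 1 with accuracy $\varphi(\epsilon)/3$, and then Markov's inequality. ∎

## 7 The Results for Nonsmooth Losses

Let $\partial_\delta F(x)$ be the Goldstein subdifferential, that is, the convex hull of the Clarke subgradients of $F$ at points within distance $\delta$ of $x$. For $G$-Lipschitz losses, the optimal one-pass method uses $\mathcal O(G^2\Delta/(\delta\epsilon^3))$ samples to make $\operatorname{dist}(0,\partial_\delta F(x))$ at most $\epsilon$ in expectation [25]. The following bound is logarithmic in $1/\delta$.

**Corollary 3.** Suppose Assumption 1 holds, every $f(\cdot\,;z)$ is $G$-Lipschitz, and $\epsilon\le G$. For every $\delta>0$, CGD finds a point with $\mathbb E\operatorname{dist}(0,\partial_\delta F(x))\le\epsilon$ from $\tilde{\mathcal O}(G^2/\epsilon^2+dG/\epsilon)$ samples.

*Proof.* Let $F_\delta(x)=\mathbb E_uF(x+\delta u)$, where $u$ is uniform in the unit ball. Lin et al. [26] show that $|F_\delta-F|\le G\delta$, that $F_\delta$ is $CG\sqrt d/\delta$-smooth, and that $\nabla F_\delta(x)\in\partial_\delta F(x)$.

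Attach an independent $u$ to each sample. Set $g(x;(z,u))=\nabla f(x+\delta u;z)$, with value zero where the gradient does not exist. By Rademacher's theorem and dominated convergence, $g$ is unbiased for $\nabla F_\delta$, and $\|g\|\le G$. Apply Theorem 1 to $F_\delta$ with $\sigma=2G$ and initial gap $\Delta+2G\delta$. ∎

## 8 Conclusion

We have shown that $\tilde{\mathcal O}(\sigma^2/\epsilon^2+d\sigma/\epsilon)$ samples suffice to find a stationary point of a nonconvex population objective, on one machine or over a network. This determines the sample complexity up to logarithms for $d\le\sigma/\epsilon$, and improves on what solving the finite-sum problem can guarantee.

The result is not a complete characterization for larger $d$. Theorem 4 shows that the term responsible for $d\sigma/\epsilon$ is necessary for answering adaptive queries. It does not show that this term is necessary for optimization, where a learner may return to earlier iterates and choose another path. The exact dependence on $d$ in that range remains open, as does the best extension to heavy-tailed noise.
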